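\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ot}{\tilde O}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sP}{\mathsf P}

\title{Deterministic Decremental Reachability and SCC\\
in Near-Linear Time on Polynomially Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a directed graph with $n$ vertices and $m$ edges that undergoes edge
deletions. Bernstein, Probst Gutenberg and Saranurak maintained its strongly
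connected components (SCC) and single-source reachability (SSR)
deterministically in total time $mn^{2/3+o(1)}$, and asked whether near-linear
time is possible. The best deterministic bound so far is
$m\cdot e^{O(\log^{5/6}m\log\log m)}$. We answer the question for all graphs
with $m\ge n^{1+\Omega(1)}$. For every fixed $\eps>0$ we obtain
\begin{itemize}
\item deterministic decremental SSR and SCC in total time $\Ot(m+n^{1+\eps})$.
\end{itemize}
Like the algorithm it improves on, ours does not report paths.

The algorithm is a barrier method in which the length scale of an edge only
grows. Most edges are handled in aggregate, so that the tools with
subpolynomial overhead are called polynomially fewer than $m$ times. Within the
same time bound we also obtain
\begin{itemize}
\item deterministic decremental thresholded transshipment, and
\item deterministic expander decomposition with inverse polylogarithmic
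conductance.
\end{itemize}
\end{abstract}

\section{Introduction}

Consider a directed graph $G=(V,E)$ that loses its edges one at a time. In the
decremental strongly connected components problem (SCC) we must keep a label at
every vertex, so that two labels agree exactly when the two vertices reach each
other. In decremental single-source reachability (SSR) we must keep the set of
vertices that a fixed source reaches. The cost of an algorithm is its total time
over all deletions, in terms of $n=|V|$ and the initial number of edges $m$.

With randomness, both problems can be solved in expected time $O(m\log^4 n)$
\cite{BPW19}. Deterministic algorithms, whose guarantees hold even if the
adversary sees their entire state, have been slower. The $O(mn)$ bound of Even
and Shiloach \cite{ES81} stood until Bernstein, Probst Gutenberg and Saranurak
\cite{BPS20} reached $mn^{2/3+o(1)}$. Their first open question asks for
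deterministic near-linear time. Van den Brand, Chen, Kyng, Liu, Meierhans,
Probst Gutenberg and Sachdeva \cite{BCK24} then obtained
$m\cdot e^{O(\log^{5/6}m\log\log m)}$. To our knowledge this is still the record
at every density. We remove the subpolynomial overhead as soon as the average
degree is $n^{\Omega(1)}$.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there is a deterministic algorithm for decremental SCC
and decremental SSR with total update time $O((m+n^{1+\eps})\log^{c}n)$, where
$c$ depends only on $\eps$. The components and the reachable set are maintained
explicitly, so a query takes $O(1)$ time.
\end{theorem}

For $m\ge n^{1+\eps}$ this is optimal up to logarithmic factors. It falls short
of the ideal statement in two ways. When $m=n^{1+o(1)}$ the bound of
\cite{BCK24} remains the best. Also, like \cite{BCK24} and unlike \cite{BPS20},
we do not answer path queries.

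\paragraph{Related Work}
The closest work is \cite{BCK24}. We take from it the dual approach, in which a
barrier function of vertex potentials is decreased by shifting the potentials on
one side of a cut. We also use two of its data structures as black boxes. Cui,
Li, Miao and Wang \cite{CLMW26} extended that approach to
$(1+\xi)$-approximate distances from a source to all vertices, in total time
$m^{1+o(1)}/\xi$ and without paths. Edge weights that make every directed cut
balanced, which serve as our certificate, appear in \cite{EMPS16,Li26,CLMW26}.
The fastest deterministic algorithm with path queries that we know of is that of
\cite{BPS20}, which takes time $mn^{1/2+o(1)}$ with a faster flow subroutine
(see \cite{BCK24}).

\subsection{Techniques}

\paragraph{Springs (Section \ref{sec:balance})}
We replace a dense expander by a star whose edges, called springs, carry a
quadratic upper bound on the expander's barrier terms. The cut structure of
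\cite{BCK24} sees only the springs. The real edges are touched only when a
spring has stretched by an inverse polylogarithmic amount.

\paragraph{Monotone scales (Section \ref{sec:balance})}
Our barrier remembers the largest slack that an edge has had and resists
compression below it. The edges of scale at most $t$ then form a decremental
graph, which bounds the number of edges that must be handled individually.
Congestion balancing \cite{BPS20} exploits monotone capacities in a similar
spirit.

\paragraph{Expander decomposition of dense graphs (Section \ref{sec:expanders})}
Springs need expanders of inverse polylogarithmic conductance, found in
near-linear time. The known deterministic algorithms \cite{CGL20,LS21,Chu23}
take almost-linear time. We reduce a dense instance to instances on polynomially
fewer vertices by placing an expander on each neighborhood, as in derandomized
squaring \cite{RV05}. Vertex blocks, which we use here, also appear in the
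deterministic sparsification algorithm of \cite{LV26}.

\subsection{Additional Results: Transshipment and Expander Decomposition}

In the transshipment problem we route given demands at minimum cost, with no
capacities.

\begin{theorem}\label{thm:trans}
Fix $\eps>0$ and $U=n^{O(1)}$. Suppose the edge costs and a threshold $F$ are
integers in $[0,U]$, and the demands are integers in $[-U,U]$ that sum to zero.
A deterministic algorithm reports after every deletion whether the demands can
be routed at cost at most $F$, in total time $\Ot(m+n^{1+\eps})$.
\end{theorem}

\begin{corollary}\label{cor:apps}
Under edge deletions, $(1+\xi)$-approximations of the $s$--$t$ distance (for
polynomially bounded nonnegative integer lengths) and of the size of a maximum
bipartite matching can be maintained deterministically in total time
$\Ot((m+n^{1+\eps})/\xi)$. In a static bipartite graph, the exact size of a
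maximum matching can be computed deterministically in time $\Ot(m+n^{1+\eps})$.
\end{corollary}

For comparison, \cite{BCK24} solves the thresholded problem, even with
capacities, in time $m^{1+o(1)}$. For the static problems, near-linear time was
known with randomization when $m\ge n^{1.5}$ \cite{BLN20}. The notation in the
next theorem is defined in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:decomp}
Fix $\eps,\delta>0$. Given an undirected multigraph $H$ with $N\le n$ vertices
and volume $\vol(H)\le n^{O(1)}$, a deterministic algorithm partitions its
vertices so that at most $\delta\,\vol(H)$ edges join different parts and
$H\{Z\}$ is a $(\log n)^{-O(1)}$-expander for every part $Z$. It takes time
$\Ot(\vol(H)+Nn^{\eps})$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

We assume that $\eps<1$ and that $n$ exceeds a suitable constant. The notation
$\Ot$ hides factors $\log^{c}n$, where $c$ may depend on $\eps$. The sizes of
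all graphs, the numbers of updates, and all capacities and their inverses are
polynomial in $n$.

For a vertex set $X$, let $\partial X$ be the set of edges with exactly one end
in $X$, in either direction. For a vector $x$ and an index set $I$, let
$x(I)=\sum_{i\in I}x_i$. A flow $f\ge0$ \emph{routes} a demand $b$ if inflow
minus outflow is $b_v$ at every vertex $v$. Given lengths $\ell$ and potentials
$y$, the \emph{slack} of $e=(u,v)$ is $s_e=\ell_e+y_u-y_v$. If $f$ routes $b$,
then
\begin{equation}\label{eq:duality}
\ell^\top f=s^\top f+b^\top y .
\end{equation}

In an undirected multigraph a loop adds one to the degree, and $\vol(X)$ is the
sum of the degrees in $X$. The graph $H\{Z\}$ is $H[Z]$ with loops added so that
all degrees are as in $H$. A \emph{$\phi$-expander} satisfies
$|\partial X|\ge\phi\,\vol(X)$ for every $X$ with at most half of the volume. If
$\Sigma$ is a capacitated graph whose nodes include $V$, and $X\subseteq V$,
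then $\capa_\Sigma(X)$ is the minimum capacity of a cut of $\Sigma$ separating
$X$ from $V\setminus X$.

We cite four results. Throughout, $\gamma=n^{o(1)}$ is a common upper bound on
the overheads in the first two.

\begin{theorem}[{\cite[Definition 5.2, Theorem 5.4]{BCK24}; see also \cite{CLMW26}}]
\label{thm:cutds}
Consider a connected undirected multigraph with capacities $u$, a vector $h$ on
the nodes that sums to zero, potentials $y$ that start at zero, and a threshold
$\xi>0$. A deterministic structure supports inserting and deleting edges, adding
a number to one entry of $h$ while subtracting it from another, and reading an
entry of $y$. If $h\ne0$, it implicitly holds a set $X^*$ and returns
$h^*=h(X^*)<0$ and $u^*\ge u(\partial X^*)$ such that
\[
|h(X)|\le\gamma\,(|h^*|/u^*)\,u(\partial X)\qquad\text{for all }X .
\]
A \emph{toggle} by $\theta\le1/u^*$ adds $\theta$ to $y$ on $X^*$. It reports
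every edge $e=\{v,w\}$ for which $u_e(y_v-y_w)$ has changed by at least $\xi$
since $e$ was inserted or last reported. The amortized time is $\gamma$ per
initial edge, operation and report, and $k$ toggles cause at most $\gamma k/\xi$
reports.
\end{theorem}

\begin{theorem}[Tree cut sparsifier \cite{BCK24}]\label{thm:tree}
For an undirected graph $\Sigma$ with integer capacities, whose size and number
of edge insertions and deletions are at most $N$, a deterministic algorithm
explicitly maintains a capacitated forest containing the nodes of $\Sigma$, in
total time $\gamma N$. For all disjoint node sets $A,B$, the minimum $A$--$B$
cut in the forest is between $1$ and $\gamma$ times the one in
$\Sigma$.\footnote{The result is stated in \cite{BCK24} for a tree. For a
disconnected graph, multiply the capacities by $M=2\gamma N$, join all nodes to
a new node by unit edges, discard the tree edges of capacity below $M$, and
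divide by $M$. This doubles $\gamma$.}
\end{theorem}

\begin{theorem}[\cite{LS21}]\label{thm:balcut}
Fix $r\ge1$. Given a connected graph with $k$ edges of integer capacity, integer
node demands $d\ge0$ with total $D>0$, and $0<\psi\le1$, a deterministic
algorithm finds in time $k\,n^{O(1/r)}$ a partition $(A,B)$ of the nodes whose
cut has capacity at most $\alpha\psi\min\{d(A),d(B)\}$, where
$\alpha=\log^{O(r^4)}n$. Either $d(A),d(B)\ge D/3$, or else $d(A)\ge D/2$ and
every cut $(X,A\setminus X)$ of the graph induced on $A$ has capacity at least
$\psi\min\{d(X),d(A\setminus X)\}$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 2.1 and 1.3]{SW19}}]\label{thm:sw}
Both of the following algorithms are deterministic.
\begin{enumerate}[nosep]
\item (Trimming) Suppose that $|\partial A|\le\phi\,\vol(A)/10$, and that
$|\partial X|\ge\phi\,\vol(X)$ for all $X\subseteq A$ with
$\vol(X)\le\vol(A)/2$. In time $O(|\partial A|\phi^{-2}\log n)$ we can find
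$A'\subseteq A$ such that $H\{A'\}$ is a $\phi/6$-expander,
$\vol(A')\ge\vol(A)-4|\partial A|/\phi$ and $|\partial A'|\le2|\partial A|$.
\item (Pruning) Let $H$ be a $\phi$-expander with $k$ edges that undergoes at
most $\phi k/10$ deletions. We can maintain a growing set $P$ such that, after
$i$ deletions, $\vol(P)\le8i/\phi$ and the current graph $H_i$ has
$H_i\{V\setminus P\}$ a $\phi/6$-expander. The total time is
$O(i\phi^{-2}\log n)$.
\end{enumerate}
\end{theorem}

We also use dynamic connectivity \cite{HLT01}, top trees \cite{AHLT05}, and
explicit expanders. For every $k$, one can build in $O(k)$ time a graph on $k$
vertices with degree at most $9$ in which $|\partial X|\ge h_0|X|$ whenever
$|X|\le k/2$, for a constant $h_0>0$ \cite{CGL20}.

\section{High-level Overview}

Give every edge length one and keep all slacks positive. The slacks on a cycle
sum to its length, so an edge of slack above $n$ lies on no cycle and can be
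dropped. Conversely, a circulation that is positive on all remaining edges shows
that each of them lies on a cycle. The derivatives of a barrier function define
a flow, and decreasing the barrier leads to one of these two outcomes. A
deletion only removes a term of the barrier. In \cite{BCK24} every edge is an
edge of the cut structure of Theorem \ref{thm:cutds}, and so costs $n^{o(1)}$.

We show the cut structure a smaller graph. Let $K=n^{\Theta(\eps)}$. Edges with
similar slack and flow are collected into expanders of degree about $K$ or more,
and each expander is replaced by a star of springs. A spring stands for many
edges, so a step of the cut structure gains a factor $K$ more than before. This
factor absorbs every $n^{o(1)}$ overhead. The forces in the springs are not real
flows, but they are small enough to be routed through the expander.

The difficulty lies with the edges that are in no dense expander. There are few
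of them at any moment, but nearly every edge may be one at some time, so we
cannot afford to show them to the cut structure one by one. Instead we keep, for
each scale $t$, a partition of the vertices into clusters such that every small
set $Y$ in a cluster has many more than $K|Y|$ edges of scale at most $t$
leaving it. The leftover edges in a cluster can then share a single star. Edges
between clusters become \emph{heavy}: they are treated individually and count
$K$ times. Scales only grow, so clusters only split, and this creates just
$nK^{O(1)}$ heavy edges. An edge also becomes heavy if its slack falls far below
its scale, but by then the barrier has stored enough energy to pay for it.

\section{The Main Components}\label{sec:components}

Theorems \ref{thm:main} and \ref{thm:trans} both follow from the next statement.
The algorithm in it may \emph{retire} edges. An edge is \emph{active} until it
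is deleted or retired.

\begin{theorem}[Flow or Potentials]\label{thm:engine}
Fix $\eps>0$. Let $G$ be a loopless decremental digraph, $T\le n^{O(1)}$ a power
of two, $\ell_e\in[1,T]$ edge lengths, and $b$ a polynomially bounded demand
that sums to zero. Assume that $b=0$ or that the active graph stays weakly
connected. There are a positive number $\cE=\Ot(m+n^{1+\eps})$, depending only
on $m,n,T,\eps$, and a deterministic algorithm with total time $\Ot(\cE)$ that
implicitly maintains potentials $y$ under which all active edges have positive
slack. It retires an edge only if its slack exceeds $T$. After initialization
and after every deletion it either
\begin{enumerate}[nosep]
\item certifies that some flow $f$, supported on the active edges and positive
on all of them, routes $b$ and has $\ell^\top f\le40\cE$; or
\item outputs $y$, which satisfies $b^\top y\ge\cE$, and halts.
\end{enumerate}
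\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\ell=1$, $b=0$ and $n\le T<2n$. The second outcome is impossible. On a
simple cycle of active edges the slacks are positive and sum to at most $T$, so
no edge of such a cycle is retired. By induction, every cycle of the current
graph consists of active edges. By the first outcome, every active edge lies on
a cycle. Hence the SCCs are the connected components of the active edges with
directions ignored. We maintain these by \cite{HLT01} and relabel the smaller
side of each split, in total time $\Ot(m+n)$. For SSR, add an edge from every
vertex to the source; the reachable set is then the SCC of the source.
\end{proof}

\paragraph{Bundles}
Let $K=\lceil n^{\eps/5}\rceil$. For a graph $Z=(V_Z,E_Z)$ with
$V_Z\subseteq V$, and for $X\subseteq V$, write
\[
\nu_Z(v)=K+\deg_Z(v),\qquad
\nu_Z[X]=\min\{\nu_Z(V_Z\cap X),\ \nu_Z(V_Z\setminus X)\}.
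\]
We call $Z$ a \emph{$\phi$-bundle} if $|E_Z\cap\partial X|\ge\phi\,\nu_Z[X]$ for
all $X$. In particular, a bundle is connected. The next lemma is proved in
Section \ref{sec:expanders}.

\begin{lemma}\label{lem:bundles}
There are $\phi\le1/2$ and $\rho\ge1$, with $\rho/\phi=\log^{O(1)}n$, and a
deterministic algorithm that partitions the edges of a fully dynamic, initially
empty, loopless undirected multigraph on $V$ into $\phi$-bundles and a
\emph{remainder}. Every set $Y$ spans at most $\rho K|Y|$ remainder edges. The
first $k$ updates take time $\Ot(k)$, cause at most $\rho k$ events in which an
edge enters or leaves a bundle or the remainder, and create at most $\rho k/K$
pairs of a bundle and one of its vertices.
\end{lemma}

\paragraph{Detecting Sparse Cuts}
In the next lemma, a \emph{cluster} is the set of vertices of $V$ in one
component of $\Sigma$. A set $Y$ is \emph{small} if it lies in a cluster $C$ and
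$|Y|\le|C|/2$.

\begin{lemma}\label{lem:sparse}
Let $\Sigma$ be as in Theorem \ref{thm:tree}, with $V$ among its nodes, and let
$\lambda>0$. With total update time $\Ot(\gamma N)$ we can, on request, either
confirm in $O(1)$ time that $\capa_\Sigma(Y)\ge\lambda|Y|$ for all small $Y$, or
list in $\Ot(|Y|)$ time a small $Y$ with $\capa_\Sigma(Y)<\gamma\lambda|Y|$.
\end{lemma}

\begin{proof}
The trees of the forest of Theorem \ref{thm:tree} correspond to the components
of $\Sigma$. Root each tree at a centroid with respect to the vertices of $V$,
and let $Y_e$ be the set of these vertices below the tree edge $e$. If $e$ has
capacity less than $\gamma\lambda|Y_e|$, return $Y_e$. Suppose there is no such
edge. Take a small $Y\subseteq C$ and a tree cut separating it from
$C\setminus Y$. One of these two sets lies entirely below the cut edges, so the
cut has capacity at least $\gamma\lambda|Y|$. Thus
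$\capa_\Sigma(Y)\ge\lambda|Y|$.

Top trees find the centroid and such an edge in $O(\log n)$ time per changed
tree. Each top-tree node stores its number of vertices of $V$. For each of its
boundary vertices $x$, it also stores the minimum, over its edges $e$, of the
capacity of $e$ minus $\gamma\lambda$ times the number of its vertices of $V$
that $e$ separates from $x$. The minimum is kept separately for edges on and off
the path between the boundary vertices. These values merge in constant time, and
the counts let us list $Y_e$.
\end{proof}

\section{Maintaining a Balanced Flow}\label{sec:balance}

This section proves Theorem \ref{thm:engine}. Let
$J=\lceil\log_2(nT)\rceil+2$, and let $W$ be the power of two in $[2JK,4JK)$.
For a sufficiently large constant $C_0$, set
\[
\Lambda=C_0\rho,\quad \eta=\frac{\phi}{400\Lambda},\quad
\kappa=\frac\eta\gamma,\quad \lambda=24\rho J^2KW^2,\quad
\cE=Jm+\gamma\lambda J^3Kn .
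\]
Then $W\le n$ and $\cE=\Ot(m+\gamma K^4n)=\Ot(m+n^{1+\eps})$. Constants hidden
by $O(\cdot)$ in this section do not depend on $C_0$.

\subsection{The Data}

\paragraph{Edges}
An active edge is \emph{light}, with multiplicity $\mu_e=1$, or \emph{heavy},
with $\mu_e=K$. It has a rounded slack $\sigma_e$ and a \emph{scale} $t_e$. Both
are powers of two, and $\sigma_e\le t_e\le T$. Its \emph{weight} is
$\omega_e=\mu_et_e/\sigma_e\ge1$. Light edges have $t_e\ge1$ and
$t_e/\sigma_e<W$. The \emph{class} of a light edge is $(t_e,\sigma_e)$, so there
are at most $J^2$ classes. Initially every edge is light and $\sigma_e=t_e$ is
the power of two nearest to $\ell_e$. Here and below, ``nearest'' refers to the
logarithmic scale.

\paragraph{Clusters and groups}
For each $t\in\{1,2,4,\dots,T\}$ we keep a partition $\cP_t$ of $V$ into
clusters, initially $\{V\}$. The partition $\cP_t$ refines $\cP_{2t}$, and every
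light edge $e$ lies inside a cluster of $\cP_{t_e}$. We run Lemma
\ref{lem:bundles} on each class, ignoring directions. This divides the active
edges into \emph{groups} $Z=(V_Z,E_Z)$ of three kinds:
\begin{itemize}[nosep]
\item a bundle of some class;
\item for each class $(t,\sigma)$ and each $C\in\cP_t$, the \emph{remainder
group}, which has vertex set $C$ and contains the remainder edges of that class
inside $C$ (possibly none);
\item a single heavy edge with its two ends.
\end{itemize}
All edges of $Z$ share values $t_Z$ and $\sigma_Z$; put $w_Z=t_Z/\sigma_Z$. In
$\deg_Z$ and in $|E_Z\cap\partial X|$ a heavy edge counts $K$ times, which makes
its group a $\phi$-bundle. For every group and every $X\subseteq V$,
\begin{equation}\label{eq:group}
|E_Z\cap\partial X|\ \le\ \nu_Z[X]\ \le\
\phi^{-1}|E_Z\cap\partial X|+
\begin{cases}
3\rho K\min\{|C\cap X|,|C\setminus X|\}&\text{for a remainder group on }C,\\
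0&\text{otherwise.}
\end{cases}
\end{equation}
For a remainder group this holds because, if $Y$ is the smaller of $C\cap X$ and
$C\setminus X$, then $\nu_Z(Y)\le K|Y|+2\rho K|Y|+|E_Z\cap\partial X|$.

\paragraph{Springs}
Each group has a center node $c_Z$, which has a potential like a vertex. For
each $v\in V_Z$ there is a \emph{spring} $a=(v,Z)$, an undirected edge between
$v$ and $c_Z$. It stores an \emph{anchor} $z_a$, and its \emph{displacement} is
$\delta_a=y_v-y_{c_Z}-z_a$. For $e=(u,v)\in E_Z$, the \emph{anchored slack} and
\emph{anchored flow} are
\[
\bar s_e=\ell_e+z_{(u,Z)}-z_{(v,Z)}=s_e-\delta_{(u,Z)}+\delta_{(v,Z)},
\qquad \bar f_e=\mu_et_e/\bar s_e^{\,2}.
\]
Both can be computed without reading $y$. We maintain $g_a$, the inflow minus
the outflow of $\bar f$ at $v$ within $E_Z$. The spring also stores older values
$\tilde g_a$ and $\hat\delta_a$ of $g_a$ and $\delta_a$, and an integer
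$d_a\in[\nu_Z(v),4\nu_Z(v)]$. Write $\sigma_a=\sigma_Z$ and
$D_a=\Lambda w_Zd_a\ge\Lambda K$.

A \emph{move} places an edge in a group or removes it from one. All changes to
groups are carried out by moves. If a move takes $d_a$ out of its range, we
\emph{resize} at once by setting $d_a=2\nu_Z(v)$. A spring is created with no
edges, $\delta_a=\hat\delta_a=\tilde g_a=0$ and $d_a=2K$. It is discarded when
$v$ leaves $V_Z$, after its edges have been removed.

\paragraph{The two black boxes}
The potentials $y$ are held by the structure of Theorem \ref{thm:cutds}, run on
the springs with threshold $\kappa/8$ and
\[
u_a=\frac{D_a}{\Lambda K\sigma_a}\ge\frac1{\sigma_a},\qquad
\Lambda K\,h=-b+\sum_{a=(v,Z)}F_a(\mathbf 1_v-\mathbf 1_{c_Z}),\qquad
F_a=\tilde g_a+\frac{2D_a\hat\delta_a}{\sigma_a^2}.
\]
Center nodes come from a reserved pool. To keep the graph connected, we join all
nodes by dummy edges of total capacity $1/(16\Lambda KT)$ and ignore their
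reports. Whenever a spring is reported, or $z_a$, $\tilde g_a$ or $d_a$ changes,
we \emph{refresh} it: we read $\delta_a$, set $\hat\delta_a=\delta_a$, reinsert
the spring and update $h$.

For each $t$ we also run Lemma \ref{lem:sparse} on the graph $\Sigma_t$ formed
by the springs of all light groups with $t_Z\le t$, with capacities $d_a$. Each
such group lies in a cluster of $\cP_t$, and remainder groups connect each
cluster. So the clusters of $\Sigma_t$ are those of $\cP_t$. Choosing the best
side for each center gives
\begin{equation}\label{eq:cap}
\sum_Z\nu_Z[Y]\le\capa_{\Sigma_t}(Y)\le4\sum_Z\nu_Z[Y],
\end{equation}
where the sums run over these groups. Let $\partial_tY$ be the set of light
edges in $\partial Y$ with $t_e\le t$.

\subsection{The Algorithm}

The procedure $\textsc{Classify}(e)$ removes $e$ from its group and sets
$\sigma_e$ to the power of two nearest to the anchored slack that $e$ had there.
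If $\sigma_e>T$, it retires $e$. Otherwise it sets
$t_e\gets\max\{t_e,\sigma_e\}$. If $e$ is light, and either
$t_e/\sigma_e\ge W$ or the call comes from Rule 4, it makes $e$ heavy and sets
$t_e\gets\sigma_e$. Finally it inserts $e$ into its class, or into a new group
if $e$ is heavy.

At the start we insert every edge into its class. A deleted edge is removed from
its class or heavy group. After either event, we repeatedly apply the first of
the following rules that is applicable.
\begin{enumerate}
\item \textbf{Re-anchor.} If $|\hat\delta_a|\ge\eta\sigma_a/2$, add $\delta_a$
to $z_a$. Update $\bar s_e$, $\bar f_e$ and $g$ for the edges of the group at
this vertex, and set $\tilde g_a=g_a$.
\item \textbf{Synchronize.} If $|g_a-\tilde g_a|>\eta D_a/\sigma_a$, set
$\tilde g_a=g_a$.
\item \textbf{Reclassify.} If $\bar s_e\notin[\sigma_e/2,2\sigma_e]$, call
$\textsc{Classify}(e)$.
\item \textbf{Split.} If Lemma \ref{lem:sparse} returns a set $Y$ for some $t$,
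call $\textsc{Classify}$ on all edges of $\partial_tY$. Then refine every
$\cP_{t'}$ with $t'\le t$ by $Y$, moving the vertices of $Y$ and the remainder
edges among them to new remainder groups.
\item \textbf{Step.} If $h\neq0$ and $|h^*|/u^*\ge\kappa$, toggle by
$\theta=\kappa/(8u^*)$.
\end{enumerate}
A state in which no rule applies is \emph{stable}. The rules preserve the stated
properties of the clusters, because the scale of a light edge never decreases
and Rule 4 leaves no light edge of scale at most $t$ across $Y$.

We keep five counters. The counter $\sA$ is the sum of $w_Z\nu_Z(v)$ over all
re-anchorings, and $\sM$ is the sum of $\omega_e$ over all moves. The counter
$\sR$ is the sum of the old weight $\omega_e$ over all uses of Rule 3. Finally,
$\sP$ counts the calls to \textsc{Classify} from Rule 4, and $\sS$ counts the
steps. The barrier term of an edge is
\[
\psi_e(s)=\mu_e\Big(\frac{t_e}{s}+\log_2\frac{T}{t_e}\Big)\ge0,
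\qquad\text{so that }\ \psi_e'(\bar s_e)=-\bar f_e .
\]
We maintain
\[
Q=\frac12\sum_e\psi_e(\bar s_e)+\frac{\Lambda\eta^2}{16}\sA
+\frac{\Lambda K\kappa^2}{16}\sS,\qquad L=\sum_e\ell_e\bar f_e .
\]
The algorithm halts and outputs $y$ if $Q>3\cE$ after some rule, or if
$L>26\cE$ in a stable state. In any other stable state it declares the first
outcome of Theorem \ref{thm:engine}.

\subsection{Analysis}

\begin{lemma}\label{lem:inv}
At all times $|\delta_a|\le\eta\sigma_a$ and
$s_e,\bar s_e\in[0.4\sigma_e,2.5\sigma_e]$. The procedure \textsc{Classify}
changes $\sigma_e$ by a factor of at most two. Initially, and after each call,
$s_e\in[\frac23\sigma_e,\frac32\sigma_e]$.
\end{lemma}

\begin{proof}
Before a step, $|\hat\delta_a|<\eta\sigma_a/2$. Also
$|\delta_a-\hat\delta_a|\le\kappa/(8u_a)\le\kappa\sigma_a/8$, since $a$ has not
been reported since its last refresh. If the step changes $\delta_a$, then
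$u^*\ge u_a$, so the change is $\theta\le\kappa\sigma_a/8$. Thus
$|\delta_a|\le\eta\sigma_a$ afterwards. All other operations leave a
displacement unchanged or set it to zero. It follows that
$|s_e-\bar s_e|\le2\eta\sigma_e$ always.

Before a step $\bar s_e\in[\sigma_e/2,2\sigma_e]$, and the step does not change
$\bar s_e$. The slack $s_e$ then stays fixed until the next step. So both slacks
lie in $[(\frac12-4\eta)\sigma_e,(2+4\eta)\sigma_e]$ until $e$ is classified.
The nearest power of two is therefore $\sigma_e/2$, $\sigma_e$ or $2\sigma_e$.
With the new value we have
$s_e/\sigma_e\in[2^{-1/2}-4\eta,2^{1/2}+4\eta]\subseteq[\frac23,\frac32]$.
\end{proof}

In particular, active edges have positive slack, and an edge is retired only if
its slack is at least $\frac43T$.

\begin{lemma}[Balance]\label{lem:balance}
In a stable state, some flow $f$ with $\bar f/2\le f\le3\bar f/2$ routes $b$.
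\end{lemma}

\begin{proof}
For $X\subseteq V$, let $I(X)$ be the total $\bar f$ entering $X$ minus the
total leaving it. By Hoffman's circulation theorem it suffices to show that
$|I(X)-b(X)|\le\frac12\bar f(\partial X)$. If $\partial X$ has no active edge,
then $b(X)=0$ by assumption and we are done. Otherwise we use that, in a stable
state,
\begin{equation}\label{eq:flowlb}
\bar f_e\ge\frac{\mu_et_e}{4\sigma_e^2}\ge\frac1{4t_e}\ge\frac1{4T}.
\end{equation}

Extend $X$ to a node set $X'$ by putting each center on the side with the larger
$\nu_Z$-mass. The springs of $Z$ cut by $X'$ then have total $d_a$ at most
$4\nu_Z[X]$. The values $g_a$ of a group sum to zero. So if every $F_a$ were
equal to $g_a$, we would have $\Lambda Kh(X')=I(X)-b(X)$. Rules 1 and 2 do not
apply, so $|F_a-g_a|\le2\eta D_a/\sigma_a$. Rule 5 does not apply, so
$|h(X')|\le\eta\,u(\partial X')$. Including the dummy edges, we get
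\begin{equation}\label{eq:imb}
|I(X)-b(X)|\le12\eta\Lambda\sum_Z\frac{t_Z}{\sigma_Z^2}\nu_Z[X]+\frac1{16T}.
\end{equation}

Rule 4 does not apply either. So \eqref{eq:group} and \eqref{eq:cap} give, for
every $Y\subseteq C\in\cP_t$ with $|Y|\le|C|/2$,
\[
\lambda|Y|\le\capa_{\Sigma_t}(Y)\le4\phi^{-1}|\partial_tY|+12\rho KJ^2|Y| .
\]
Hence $|Y|\le8|\partial_tY|/(\phi\lambda)$. Summing over the clusters and using
\eqref{eq:flowlb},
\[
\sum_{C\in\cP_t}\min\{|C\cap X|,|C\setminus X|\}
\le\frac{8|\partial_tX|}{\phi\lambda}
\le\frac{32t}{\phi\lambda}\bar f(\partial X).
\]
Now apply \eqref{eq:group} to the sum in \eqref{eq:imb}. By \eqref{eq:flowlb},
the terms $\phi^{-1}|E_Z\cap\partial X|$ contribute at most
$4\bar f(\partial X)/\phi$. A class $(t,\sigma)$ has $t/\sigma^2\le W^2/t$, so
the remaining terms contribute at most
\[
J^2\cdot W^2\cdot3\rho K\cdot\frac{32}{\phi\lambda}\bar f(\partial X)
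=\frac4\phi\bar f(\partial X).
\]
The right side of \eqref{eq:imb} is therefore at most
$(96\eta\Lambda/\phi+\frac14)\bar f(\partial X)\le\frac12\bar f(\partial X)$.
\end{proof}

\begin{lemma}[Counting]\label{lem:count}
The sets $Y$ in Rule 4 have total size at most $nJ^2$. Moreover
\[
Jm+JK\sP\le\cE,\qquad \sM=O(\rho(\cE+\eta\sA)),\qquad \sR\le12\eta(\sA+\sM).
\]
\end{lemma}

\begin{proof}
When a vertex is in a set $Y$ returned for $t$, its cluster in $\cP_t$ at least
halves. So each vertex is in at most $J^2$ sets $Y$ in total. By
\eqref{eq:group} and \eqref{eq:cap}, $|\partial_tY|<\gamma\lambda|Y|$. Thus
$\sP\le\gamma\lambda nJ^2$, which gives the first inequality.

While an edge is between groups, let $\bar s_e=s_e$. By Lemma \ref{lem:inv},
$\bar s_e$ must change by at least $\sigma_e/6$ between a classification of $e$
(or the start) and the next use of Rule 3 on $e$. It changes only when $e$ is
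moved or one of its two springs is re-anchored. Each such event changes it by at
most $2\eta\sigma_e$, and $e$ accounts for $\omega_e$ of the resulting increase
of $\sM$ or $\sA$. This gives the bound on $\sR$.

Rule 3 at most doubles the weight of an edge. This includes the case where the
edge becomes heavy, since its weight then goes from $W/2$ to $K$. So the
insertions into classes and heavy groups have total weight at most
$m+2\sR+K\sP$. Each removal matches an earlier insertion. All edges of a class
have the same weight, so by Lemma \ref{lem:bundles} these updates cause moves of
total weight $O(\rho(\cE+\sR))$. Refining the partitions moves at most
$\rho K|Y|$ edges per class, twice each, for a total weight of at most
$2\rho KWJ^2\cdot nJ^2\le\cE$. Therefore
$\sM=O(\rho(\cE+\eta\sA+\eta\sM))$. As $\rho\eta\le1/C_0$, the last term can be
absorbed on the left.
\end{proof}

\begin{lemma}[Energy]\label{lem:energy}
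After every rule, $Q\le2\cE+b^\top y$.
\end{lemma}

\begin{proof}
Define
\[
\Psi=\sum_e\psi_e(\bar s_e)-b^\top y+
\sum_a\Big(\tilde g_a\delta_a+\frac{D_a\delta_a^2}{\sigma_a^2}
+\eta\sigma_a|g_a-\tilde g_a|\Big).
\]
Before the edges are first placed in groups, $\Psi\le Jm$. On the range given by
Lemma \ref{lem:inv} we have $|\psi_e'|=O(\omega_e/\sigma_e)$ and
$\psi_e''=O(\omega_e/\sigma_e^2)$. We go through the operations that change
$\Psi$.

\emph{Synchronizing} does not increase $\Psi$, since
$|\delta_a|\le\eta\sigma_a$. For the same reason a spring with $g_a=0$ has a
nonnegative term, so discarding it does not increase $\Psi$. A new spring has
term zero.

\emph{A step} changes each cut spring's displacement by $\pm\theta$. We have
$\theta\le\kappa\sigma_a/8$ and $|\delta_a-\hat\delta_a|\le\kappa\sigma_a/8$ for
these springs, and $\theta\sum_au_a\le\kappa/8$ over them. So $\Psi$ changes by
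at most
\[
\Lambda K\theta h^*+\sum_{a\text{ cut}}\frac{D_a\theta}{\sigma_a}
\cdot\frac{2|\delta_a-\hat\delta_a|+\theta}{\sigma_a}
\le\Lambda K\Big(-\frac{\kappa^2}8+\frac{3\kappa^2}{64}\Big)
\le-\frac{\Lambda K\kappa^2}{16}.
\]

\emph{Re-anchoring} $a=(v,Z)$ follows a refresh with no step in between, so
$|\delta_a|\ge\eta\sigma_a/2$. For the analysis, synchronize $a$ first. The term
of $a$ then drops from $g_a\delta_a+D_a\delta_a^2/\sigma_a^2$ to zero. By
Taylor's theorem, the barrier terms of the edges at $v$ change by
$g_a\delta_a+O(\eta^2w_Z\nu_Z(v))$. Each of these edges changes $g$ at its other
spring by $O(\eta\omega_e/\sigma_e)$, which adds $O(\eta^2\omega_e)$ to $\Psi$.
Since $D_a\delta_a^2/\sigma_a^2\ge\Lambda\eta^2w_Z\nu_Z(v)/4$ and $\Lambda$ is
large, $\Psi$ decreases by at least $\Lambda\eta^2w_Z\nu_Z(v)/8$.

\emph{A move} changes $\bar s_e$ by at most $2\eta\sigma_e$, and changes two
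values $g_a$ by $O(\omega_e/\sigma_e)$. It adds $O(\eta\omega_e)$. \emph{A
resize} adds $O(\Lambda\eta^2w_Z\nu_Z(v))$. It comes after the degree has
changed by $\Omega(\nu_Z(v))$ since the previous resize. As $\Lambda\eta\le1$,
we can charge it at the rate $O(\eta\omega_e)$ to the moves responsible.

It remains to consider changes to $\psi_e$ while $e$ is between groups.
\emph{Deleting or retiring} $e$ removes a nonnegative term. \emph{Doubling}
$t_e$ changes $\psi_e$ by $\mu_e(t_e/s_e-1)$, which is negative because
$s_e\ge\frac43t_e$ for the old $t_e$. An edge that \emph{becomes heavy} gets
$t_e=\sigma_e\ge1/W$, so its new term is at most
$K(\frac32+\log_2(TW))\le JK$. If this happens in Rule 3, its old term was at
least $\frac23W\ge JK$, and $\Psi$ does not increase. In Rule 4 the increase is
at most $JK$.

Adding up,
\[
\Psi\le Jm+JK\sP+O(\eta\sM)-\frac{\Lambda\eta^2}8\sA
-\frac{\Lambda K\kappa^2}{16}\sS .
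\]
By Lemma \ref{lem:count}, the term $O(\eta\sM)$ is
$O(\rho\eta\cE+\rho\eta^2\sA)$. For large $C_0$ this is at most
$\cE+\Lambda\eta^2\sA/16$. Hence
$\Psi+\Lambda\eta^2\sA/16+\Lambda K\kappa^2\sS/16\le2\cE$.

Finally, the term of a spring is at least $g_a\delta_a$, and
$|\sum_ag_a\delta_a|\le\sum_e2\eta\sigma_e\bar f_e
\le\frac12\sum_e\psi_e(\bar s_e)$. So
$\Psi\ge\frac12\sum_e\psi_e(\bar s_e)-b^\top y$, and the lemma follows.
\end{proof}

\paragraph{Correctness}
If the algorithm halts with $Q>3\cE$, then $b^\top y\ge\cE$ by Lemma
\ref{lem:energy}. In a stable state with $Q\le3\cE$, take $f$ from Lemma
\ref{lem:balance}. It satisfies
$s^\top f\le\frac32\sum_e\bar f_es_e\le2\sum_e\psi_e(\bar s_e)\le12\cE$. If
$L>26\cE$, then \eqref{eq:duality} gives $b^\top y\ge L/2-12\cE\ge\cE$.
Otherwise $\ell^\top f\le\frac32L\le40\cE$.

\paragraph{Running Time}
Until the last rule we have $Q\le3\cE$. So $\sA=\Ot(\cE)$ and
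$\sS=\Ot(\gamma^2\cE/K)$, and Lemma \ref{lem:count} gives $\sM,\sR=\Ot(\cE)$. A
final re-anchoring touches at most $m$ edges, and the bounds cover every other
final rule.

Work on real edges uses only stored values. It takes polylogarithmic time per
move and per edge at a re-anchored spring, plus $\Ot(m)$ to scan the edges at
all sets $Y$. Together with Lemma \ref{lem:bundles}, this is $\Ot(\cE)$.

Next we count the operations on springs.
\begin{itemize}[nosep]
\item There are at most $\sA/K$ re-anchorings and $O(\sM/K)$ resizes.
\item A synchronization needs $g_a$ to change by at least
$\eta\Lambda K/\sigma_a$. A move of $e$, or a re-anchoring at an end of $e$,
changes two values $g_a$ by $O(\omega_e/\sigma_e)$. So there are
$O((\sA+\sM)/(\eta\Lambda K))$ synchronizations.
\item Bundles get $\Ot(\cE/K)$ springs in total, by Lemma \ref{lem:bundles}.
Heavy edges get $O(\sM/K)$, and remainder groups get $O(nJ^4)=O(\cE/K)$.
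\item The steps cause at most $8\gamma\sS/\kappa$ reports.
\end{itemize}
Thus the cut structure and the at most $J$ instances of Lemma \ref{lem:sparse}
have size and number of operations $\Ot(\gamma^4\cE/K)$, and we reserve that
many nodes. Their total time is $\Ot(\gamma^5\cE/K)=O(\cE)$, because
$K=n^{\Omega(1)}$.

Since $Q\le3\cE$ bounds $t_e/\sigma_e$, all slacks, flows, capacities and step
sizes lie between $n^{-O(1)}$ and $n^{O(1)}$. Rounding flows and steps to a
sufficiently small inverse polynomial does not affect any estimate above, so
$O(\log n)$-bit numbers suffice. This proves Theorem \ref{thm:engine}.

\section{Expander Decomposition of Dense Graphs}\label{sec:expanders}

\subsection{The Static Algorithm}

\begin{proof}[Proof of Theorem \ref{thm:decomp}]
Let $\beta=\lceil n^{\eps/2}\rceil$. We prove the theorem for $N\le\beta^j$ and
every fixed $\delta$, by induction on $j$. The case $j=0$ is trivial, and
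$j\le\lceil2/\eps\rceil$ suffices. Each round of the induction may increase the
exponents of the logarithms. Let $\phi_j$ be the conductance obtained for $j$
with the constant $h_0/40$ in place of $\delta$, and let $H$ have
$N\le\beta^{j+1}$ vertices.

\paragraph{Step 1: A sparsifier}
In time $\Ot(\vol(H)+Nn^\eps)$ we build a union $\Sigma$ of stars with new
centers and $\Ot(\beta N)$ edges, such that
\begin{equation}\label{eq:sparsifier}
|\partial X|\le\capa_\Sigma(X)\le q\,|\partial X|\quad\text{for all }X,
\qquad\text{where } q=O(\phi_j^{-1}\log n).
\end{equation}
Ignore loops and orient the other edges arbitrarily. Divide the vertices into at
most $\beta$ blocks of size at most $\beta^j$. We work in rounds, each of which
removes at least half of the remaining edges.

For a block $B$, let $E_B$ be the set of remaining edges with head in $B$, and
let $E_{v,B}$ be those with tail $v$. Put an explicit expander on the
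\emph{elements} of each set $E_{v,B}$. Form a multigraph $H_B$ on $B$ as
follows. For each expander edge, join the heads of its two elements. For each
element, add a loop at its head. Then $\vol(H_B)\le10|E_B|$. Decompose $H_B$ by
induction, cutting at most $h_0|E_B|/4$ edges.

The parts of $B$ divide each $E_{v,B}$ according to heads. Select a largest
piece of each $E_{v,B}$. Every other piece has at most half of the elements, so
at least $h_0$ expander edges per element leave it. These are all cut edges, and
each is counted at most twice. Hence at most $|E_B|/2$ elements are unselected.

For a part $Z$, let $E_Z$ be the set of remaining edges with head in $Z$, and
let $E'_Z\subseteq E_Z$ be the selected ones. Add a star that joins a new center
to each end $x$ of an edge of $E'_Z$, with capacity $\deg_{E'_Z}(x)$. Then
remove the selected edges. In one round a vertex joins at most one star as a
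head and $\beta$ stars as a tail, which gives the size bound.

The star of $Z$ contributes to $\capa_\Sigma(X)$ the smaller of the
$E'_Z$-volumes of $X$ and its complement. This is at least
$|E'_Z\cap\partial X|$, which gives the lower bound in \eqref{eq:sparsifier}.
For the upper bound, assume by symmetry that $Z\cap X$ has at most half of the
$H_B$-volume of $Z$. Let $k$ edges of $E_Z$ have their head in $X$. Because of
the loops, that volume is at least $k$. So at least $\phi_jk$ edges of $H_B$
join $Z\cap X$ to $Z\setminus X$. Each of them comes from two edges of $E_Z$
with a common tail and with heads on opposite sides, one of which is in
$\partial X$. An element is used at most $9$ times, so
$\phi_jk\le9|E_Z\cap\partial X|$. The $E'_Z$-volume of $X$ is thus at most
\[
2k+|E_Z\cap\partial X|\le19\phi_j^{-1}|E_Z\cap\partial X| .
\]
The sets $E_Z$ of one round are disjoint and there are $O(\log n)$ rounds. This
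proves \eqref{eq:sparsifier}. The time bound follows because the blocks are
disjoint.

\paragraph{Step 2: The decomposition}
We follow the recursion of \cite{SW19}, finding the cuts in $\Sigma$. Fix
$\psi=\delta/(2\alpha\log_2\vol(H))$ and $\phi'=\psi/q$, where $\alpha$ is from
Theorem \ref{thm:balcut} and we assume $\delta\le1$ and $\vol(H)\ge2$. Treat
connected components separately, and stop at single vertices. For the current
graph $H'$, build $\Sigma$ and apply Theorem \ref{thm:balcut} with the degrees
as demands and with demand zero at the centers. For a large enough
$r=O(1/\eps)$ this takes time $\Ot(|V(H')|\,n^\eps)$. Let $A$ and $B$ be the
vertices of $H'$ on the two sides. By \eqref{eq:sparsifier},
$|\partial A|\le\alpha\psi\min\{\vol(A),\vol(B)\}$.

If both sides have volume at least $\phi'\vol(H')/20$, recurse on $H'\{A\}$ and
$H'\{B\}$. Otherwise we are in the second case of Theorem \ref{thm:balcut}. Then
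\eqref{eq:sparsifier} gives $|\partial X|\ge\phi'\vol(X)$ for all $X\subseteq A$
with $\vol(X)\le\vol(A)/2$. Also $|\partial A|\le\vol(B)\le\phi'\vol(A)/10$.
Trimming yields a $\phi'/6$-expander $H'\{A'\}$. Output $A'$ and recurse on its
complement $B'$, which satisfies
\[
\vol(B')\le\Big(\frac1{20}+\frac15\Big)\vol(H'),\qquad
|\partial B'|\le2\alpha\psi\,\vol(B').
\]
Every cut has at most $2\alpha\psi$ times as many edges as the volume of its
smaller side. A vertex is on the smaller side at most $\log_2\vol(H)$ times, so
at most $\delta\,\vol(H)$ edges are cut. The recursion has depth
$O(\log n/\phi')$, and each level takes time $\Ot(\vol(H)+Nn^\eps)$.
\end{proof}

\subsection{Maintaining Bundles}

The dynamic part is the standard combination of a binary counter with pruning,
as in \cite{BBG20}.

\begin{proof}[Proof of Lemma \ref{lem:bundles}]
We first process a static set of $k$ edges. Repeatedly remove a vertex of degree
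less than $K$ and put its edges in the remainder. The edges removed in this way
can be oriented with out-degree less than $K$. What is left is a graph $H$ with
at most $2k/K$ vertices. Apply Theorem \ref{thm:decomp} to $H$ with exponent
$\eps/5$ and $\delta=1/4$. This takes time $\Ot(k)$ and gives some conductance
$\phi_0$.

Each part $Z$ with at least two vertices becomes a bundle. We start pruning on
$H\{Z\}$ with $K$ more loops at each vertex. The loops at most double the
degrees, so this graph is a $\phi_0/2$-expander. While it is pruned, the degree
of $v$ in it stays at least $\nu_Z(v)$. So $Z$ stays a $\phi$-bundle for
$\phi=\phi_0/12$. Repeat the whole procedure on the at most $k/2$ edges between
parts. In total this takes time $\Ot(k)$, creates $O(k/K)$ vertex--bundle pairs,
and leaves a remainder that can be oriented with out-degree $O(K\log n)$.

For the dynamic problem we keep $O(\log n)$ levels. On insertion number $x$, let
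$2^i$ be the largest power of two dividing $x$. The new edge and all edges at
levels below $i$ go to level $i$, which is empty at that moment. These at most
$2^i$ edges are processed statically. A deleted edge is dropped from the
remainder or passed to the pruning algorithm of its bundle. Pruned vertices
leave the bundle, and their edges are inserted again as new edges. When a bundle
would exceed the number of deletions allowed by Theorem \ref{thm:sw}, we
dissolve it and insert all its edges again.

A deletion causes $O(1/\phi)$ insertions, amortized, and insertions cause no
pruning. So $k$ updates lead to $k'=O(k/\phi)$ insertions. Level $i$ is built at
most $k'/2^i$ times, which gives the bounds on time, events and pairs. The whole
remainder can be oriented with out-degree $O(K\log^2n)$, which bounds the number
of its edges spanned by any set.
\end{proof}

\section{Decremental Transshipment}

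\begin{proof}[Proof of Theorem \ref{thm:trans}]
Let $c$ be the costs and $d$ the demands. Add a hub vertex with edges of cost
$F+1$ to and from every vertex. Optimal flows can be taken integral, so this
does not change whether the optimum is at most $F$.

We work in at most $k^*=\lceil80\ln(2F+2)\rceil+1$ epochs. Let
$\zeta=1/(4k^*n^2U)$. At the start of epoch $k$ we have potentials $p$,
initially zero, with $c_e+(k-1)\zeta+p_u-p_v\ge0$ on every edge $e=(u,v)$. Let
$\Gamma=F+1-d^\top p$.

Suppose $\Gamma\le1/2$. By weak duality, every flow routing $d$ costs at least
$F+1/2$ under the costs $c+(k-1)\zeta$. Some optimal flow for $c$ consists of at
most $nU$ unit paths with at most $n$ edges each, so the perturbation adds at
most $1/4$ to its cost. The optimum therefore exceeds $F$, now and after all
later deletions.

Otherwise, run Theorem \ref{thm:engine} with
\[
\ell_e=(c_e+k\zeta+p_u-p_v)/\zeta\ge1,\qquad b=(80\cE\zeta/\Gamma)\,d,
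\]
where $T$ is the least power of two above $(3U+3)/\zeta$. Every edge lies on a
cycle through the hub whose other edges are hub edges and whose length is less
than $T$. So $\ell_e\le T$, no edge is ever retired, and the active graph stays
connected.

In the first outcome, the flow $f'=f\,\Gamma/(80\cE\zeta)$ routes $d$, and
\[
c^\top f'\le\zeta\,\ell^\top f'+d^\top p\le\Gamma/2+d^\top p<F+1 .
\]
By integrality the optimum is at most $F$. In the second outcome, we set
$p\gets p+\zeta y$ and start the next epoch. The slacks are positive, so the new
$p$ satisfies its invariant. Also $\Gamma$ decreases by
$\zeta d^\top y\ge\Gamma/80$. Hence $\Gamma\le1/2$ by epoch $k^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:apps}]
The $s$--$t$ distance is the optimum for a unit demand. For matching, pad the
two sides to a common size $n'$. Give each left vertex a unit supply and each
right vertex a unit demand, and direct the edges from left to right at cost
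zero. Add a vertex with an edge of cost one from every left vertex and an edge
of cost zero to every right vertex. The optimum is $n'$ minus the maximum
matching size. The distance and the matching size are monotone under deletions,
so it suffices to test $O(\xi^{-1}\log n)$ geometrically spaced values one after
another. In the static case, use binary search.
\end{proof}

\section{Conclusion}

Decremental SSR and SCC can be solved deterministically in near-linear time on
all graphs with $n^{1+\Omega(1)}$ edges. We leave the following open.
\begin{itemize}
\item Is deterministic time $\Ot(m)$ possible on sparse graphs? Our reduction
decreases the number of edges but not the number of vertices, and Theorem
\ref{thm:decomp} is near-linear only on polynomially dense graphs.
\item Can path queries be supported deterministically in near-linear, or even
almost-linear, total time? Lemma \ref{lem:balance} shows that a circulation
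exists but does not construct one.
\item Does the bound extend to approximate distances from a source to all
vertices? The certificate of \cite{CLMW26} needs flows inversely proportional to
slacks, a property that monotone scales give up.
\end{itemize}

\end{document}
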